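\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oh}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\RHom}{\mathbf R\!\operatorname{Hom}}
\newcommand{\AHilb}{A\text{-}\operatorname{Hilb}}
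\newcommand{\GHilb}{G\text{-}\operatorname{Hilb}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\title{How to base the K theory of $\AHilb\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reid \cite{R} conjectured that whenever $\GHilb\C^n$ is a crepant resolution of $\C^n/G$, its tautological bundles form a $\Z$-basis of its K theory. Bridgeland, King and Reid proved this under a dimension hypothesis that fails for $n\ge4$ as soon as a divisor is contracted to a point. We prove the conjecture for Abelian groups in every dimension, and for all groups in dimension~4, where we also obtain a derived equivalence. In the Abelian case, crepancy alone makes the Hilbert scheme nonsingular along its birational component, and the barycentric subdivision of a simplex resolves every monomial cluster on that component.
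\end{abstract}

\section{Statement of the result}

\subsection{Tautological bundles and Reid's conjecture}\label{ssec:taut}
Let $G\subset\SL(n,\C)$ be a finite group acting on $V=\C^n$, with $n\ge2$. Set
\[
S=\C[V],\qquad R=S^G,\qquad X=\Spec R,\qquad \La=S\rtimes G.
\]
A \emph{$G$-constellation} is a $\La$-module isomorphic to the regular representation of $G$. For a generic stability parameter $\theta$, the $\theta$-stable constellations have a fine moduli scheme $\sM_\theta$; see \cite{CI}. One choice of $\theta$ gives $\GHilb\C^n$, whose points are the \emph{$G$-clusters}, that is, the constellations of the form $\Oh_Z=S/I_Z$.

The \emph{birational component} of $\sM_\theta$ is the closure of the set of free orbits. Write $Y$ for its normalisation and $f\colon Y\to X$ for the natural projective birational morphism. We call $f$ \emph{crepant} if $K_Y=f^*K_X$. This does not presuppose that $Y$ is nonsingular.

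The universal family is a vector bundle $\sT$ on $Y$ with a left action of $\La$; write $E_y$ for its fibre at $y$. It gives adjoint functors
\[
\Psi(E)=\sT^\vee\Lotimes_\La E \qquad\text{and}\qquad \Phi(\sF)=\RG(Y,\sT\otimes\sF)
\]
between $D^b(\La)$ and $D^b(Y)$, with $\Psi$ the left adjoint. View an irreducible representation $\rho$ of $G$ as a $\La$-module supported at the origin, and set
\[
\sR_\rho=\Hom_G(\rho,\sT)\qquad\text{and}\qquad \sS_\rho=\Psi(\rho).
\]
The $\sR_\rho$ are the \emph{tautological bundles}. The complexes $\sS_\rho$ are supported on the projective variety $Y_0=f^{-1}(0)$.

Reid's Main Conjecture (\cite{R}, Conjecture~4.1 and Remark~4.2) concerns the case that $Y=\GHilb\C^n$ is a crepant resolution. It says that the $\sR_\rho$ form a $\Z$-basis of the Grothendieck group $K(Y)$, and that suitable combinations of their Chern classes give a $\Z$-basis of $H^*(Y,\Z)$. A stronger form asks that they also base the derived category.

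\subsection{Ratios of monomials}\label{ssec:ratios}
Suppose that $G=A$ is Abelian, acting diagonally on coordinates $x_1,\dots,x_n$, and that $\sM_\theta=\AHilb\C^n$. Let $M\subset\Z^n$ be the lattice of invariant Laurent monomials. It contains $w=(1,\dots,1)$. The variety $Y$ is toric, and its fan subdivides the positive orthant \cite{N,CMT}. Crepancy means that the primitive vector $v$ on each ray lies in the junior simplex, that is, $v(w)=1$.

If $Y$ is also nonsingular, it is covered by affine pieces
\[
U=\Spec\C[t_1,\dots,t_n],\qquad t_i=x^{\xi_i},
\]
where $\xi_1,\dots,\xi_n$ is a basis of $M$ satisfying
\begin{equation}\label{eq:sum}
\xi_1+\dots+\xi_n=w.
\end{equation}
For $I\subset\{1,\dots,n\}$, put $\xi_I=\sum_{i\in I}\xi_i$ and $t_I=\prod_{i\in I}t_i$. Write $\xi_I=\xi_I^+-\xi_I^-$ for the decomposition into positive and negative parts.

\subsection{The main results}

\begin{theorem}\label{th:1}
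Let $A\subset\SL(n,\C)$ be a finite Abelian group and $Y$ the normalisation of the birational component of $\AHilb\C^n$. Assume that $Y\to\C^n/A$ is crepant. Then:
\begin{enumerate}
\item[(i)] $Y$ is nonsingular, and is a connected component of the scheme $\AHilb\C^n$.
\item[(ii)] The $\sR_\rho$ form a $\Z$-basis of $K(Y)$, and $\chi(\sR_\rho\otimes\sS_\si)=\delta_{\rho\si}$.
\item[(iii)] The $\sR_\rho$ generate $D^b(Y)$ under shifts and cones.
\item[(iv)] There are $|A|$ virtual sums of the $\sR_\rho$ whose Chern characters have leading terms forming a $\Z$-basis of $H^*(Y,\Z)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:2}
Under the same assumption, the universal cluster over each affine piece $U$ is defined by the $2^n-1$ equations
\begin{equation}\label{eq:eqns}
x^{\xi_I^+}=t_I\,x^{\xi_I^-}\qquad\text{for }\emptyset\ne I\subset\{1,\dots,n\}.
\end{equation}
The monomial cluster at $t=0$ has a free resolution over $S$ whose $k$th term is based by the chains $\emptyset\ne I_1\subsetneq\dots\subsetneq I_k$. It is the cellular resolution on the barycentric subdivision of an $(n-1)$-simplex.
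\end{theorem}

\begin{theorem}\label{th:3}
Let $G\subset\SL(n,\C)$ be any finite group and $\theta$ generic. Assume that the birational component $Y$ is a connected component of the scheme $\sM_\theta$, and is a crepant resolution of $X$.
\begin{enumerate}
\item[(i)] Suppose that $n\le5$, or more generally that $\dim Y\times_XY\le n+3$. Then $\chi(\sR_\rho\otimes\sS_\si)=\delta_{\rho\si}$. The $\sR_\rho$ form a $\Z$-basis of $K(Y)/\ker(\ch)$, and their Chern characters base $H^*(Y,\Q)$.
\item[(ii)] If $n=4$, then $\Phi\colon D^b(Y)\to D^b(\La)$ is an equivalence. In particular, the $\sR_\rho$ form a $\Z$-basis of $K(Y)$.
\end{enumerate}
\end{theorem}

The next consequence says that the McKay quiver computes the Euler form of $Y$.

\begin{cor}\label{cor:quiver}
In the situation of Theorem~\ref{th:1} or Theorem~\ref{th:3}(i),
\[
\chi(\sS_\rho,\sS_\si)=\sum_k(-1)^k\dim\Hom_G\bigl(\rho\otimes\textstyle\bigwedge^kV^*,\si\bigr).
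\]
\end{cor}

The conjecture for non-Abelian groups with $n\ge5$ is not settled here beyond Theorem~\ref{th:3}(i). We also do not prove that $\Phi$ is an equivalence for $n\ge5$, even for Abelian groups; see \ref{ssec:left}.

\subsection{Earlier work}
The conjecture is modelled on the theorem of Gonzalez-Sprinberg and Verdier \cite{GV} for $n=2$. For Abelian groups with $n=3$, Nakamura \cite{N} and Craw and Reid \cite{CR} calculated $\AHilb\C^3$. Ito and Nakajima \cite{IN} proved the statement on K theory, and Craw \cite{C} constructed the basis of cohomology. For $n=3$, the equations (\ref{eq:eqns}) are Nakamura's seven equations (\cite{CR}, \S4).

Bridgeland, King and Reid \cite{BKR} proved that $\Phi$ is an equivalence if $\dim Y\times_XY\le n+1$. This covers $n\le3$, and also symplectic examples such as Haiman's \cite{H}. However, a divisor contracted to a point makes this dimension equal to $2n-2$. Kawamata \cite{K} constructed a derived equivalence for every projective crepant resolution of an Abelian quotient. His equivalence is a composite of toric wall crossings, and does not determine the classes of the tautological bundles. Yamagishi \cite{Y} expects the universal family to give an equivalence whenever a crepant resolution of an Abelian quotient is a moduli space of constellations.

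For $n\ge4$, the scheme $\AHilb\C^n$ can be discrepant, singular or reducible \cite{R4,Sa}. By Theorem~\ref{th:1}(i), it can only be singular at a point of the birational component if that component is discrepant.

We use several ideas from elsewhere. The complex $\sK$ of Section~\ref{sec:split} is that of \cite{IN} and \cite{BKR}, and the dimension count of \ref{ssec:count} is adapted from \cite{BKR}. Splitting $\sK$ imitates the splitting in homology of a map of degree one between manifolds. Lemma~\ref{lem:lef} is the usual diagonal argument for the Lefschetz formula; compare \cite{CW}. The rooted resolutions of \ref{ssec:rooted} go back to Lyubeznik \cite{L} and Novik \cite{No}. Barycentric resolutions were known for the ideals attached to graph Laplacians \cite{PoS,MS}.

\section{Splitting off the diagonal}\label{sec:split}
In Sections \ref{sec:split} and \ref{sec:euler}, $G$ and $\theta$ are arbitrary, and we assume only that $f$ is crepant. Then $Y$ has canonical singularities, since $X$ does. Hence $Y$ is Cohen--Macaulay (\cite{KM}, Theorem~5.22), and so Gorenstein with $\omega_Y\cong\Oh_Y$.

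Let $X^\circ\subset X$ be the set of free orbits. Its complement has codimension $\ge2$, because $G$ contains no reflections. Over $X^\circ$, the morphism $f$ is an isomorphism and $\La=\mathcal End\,\sT$.

\subsection{The McKay complex}\label{ssec:K}
Write $p_1,p_2$ for the projections of $Y\times Y$, $s$ for the exchange of factors, and $\De$ for the diagonal. A perfect complex $B$ of $\La$-bimodules gives a perfect complex
\[
\Theta(B)=p_1^*\sT^\vee\Lotimes_\La B\Lotimes_\La p_2^*\sT
\]
on $Y\times Y$. Let $B^!=\RHom_{\La\otimes\La^{\rm op}}(B,\La\otimes\La)$ be the dual complex of bimodules. There is an isomorphism
\begin{equation}\label{eq:dual}
\Theta(B)^\vee\cong s^*\Theta(B^!),
\end{equation}
natural in $B$. It suffices to see this for free bimodules, and for $B=\La\otimes\La$ both sides are $\sT\boxtimes\sT^\vee$.

The Koszul complex of $V$ is a projective bimodule resolution of $\La$ of length $n$. It shows that $\La^!\cong\La[-n]$, because $\bigwedge^nV$ is the trivial representation. In particular, Serre duality
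\[
\RHom_\La(E,E')^*\cong\RHom_\La(E',E)[n]
\]
holds if $E$ has finite length and $E'\in D^b(\La)$.

The \emph{McKay complex} is $\sK=\Theta(\La)$. It is the Fourier--Mukai kernel of $\Psi\Phi$, and is supported on $Y\times_XY$. By (\ref{eq:dual}),
\begin{equation}\label{eq:selfdual}
\sK\cong s^*\sK^\vee[n].
\end{equation}
Its fibres are given by
\begin{equation}\label{eq:fibre}
\Tor_k(\sK,\C_{(y,y')})=\Tor_k^\La(E_y^*,E_{y'})=\Ext^k_\La(E_{y'},E_y)^*.
\end{equation}
Pairing $\sT^\vee$ with $\sT$ defines a morphism $\ep\colon\sK\to\Oh_\De$, which is the counit of the adjunction. It is an isomorphism over $X^\circ$.

\subsection{Crepant implies nonsingular}

\begin{prop}\label{prop:split}
The morphism $\ep$ has a section, so that
\[
\sK\cong\Oh_\De\oplus\sN
\]
for some perfect complex $\sN$. The variety $Y$ is nonsingular, and the $\sR_\rho$ generate $D^b(Y)$ under shifts, cones and direct summands.
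\end{prop}

\begin{proof}
Since $Y$ is Gorenstein with trivial canonical sheaf, Grothendieck duality gives $\Oh_\De^\vee\cong\Oh_\De[-n]$. Dualising $\ep$ and using (\ref{eq:selfdual}) gives a morphism
\[
\eta=s^*\ep^\vee[n]\colon\ \Oh_\De\to\sK.
\]
The composite $\ep\eta$ belongs to $\Hom(\Oh_\De,\Oh_\De)=R$. Both $\ep$ and $\eta$ are isomorphisms over $X^\circ$, so this function has no zero on $X^\circ$. The complement of $X^\circ$ has codimension $\ge2$, so $\ep\eta$ is a unit.

Thus $\Oh_\De$ is a summand of a perfect complex, and is perfect. Restricting to $\{y\}\times Y$ shows that $\C_y$ is perfect, so $Y$ is nonsingular.

Finally, each $\sF\in D^b(Y)$ is a summand of $\Psi\Phi(\sF)$. The complex $\Phi(\sF)$ has a finite resolution by finitely generated projective $\La$-modules. Hence $\sF$ is built from $\Psi(\La)=\sT^\vee$ by shifts, cones and summands. Applying this to $\sF^\vee$ gives the last statement.
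\end{proof}

We have $\Tor_k(\Oh_\De,\C_{(y,y)})=\bigwedge^kT_y^*Y$. So by (\ref{eq:fibre}), $\dim\Ext^*_\La(E_y,E_y)\ge2^n$, with equality if and only if $(y,y)\notin\Supp\sN$. We study the condition
\begin{equation}\label{eq:star}
\Supp\sN\cap\De=\emptyset.
\end{equation}
It involves only one constellation at a time. In contrast, $\sN=0$ is a condition on all pairs of constellations.

\section{Euler characteristics only see the diagonal}\label{sec:euler}

\subsection{A Lefschetz lemma}
For $\sF\in D^b(Y)$, write $\ev_\sF\colon\sF\boxtimes\sF^\vee\to\Oh_\De$ for evaluation. Its dual is
\[
\coev_\sF=s^*\ev_\sF^\vee[n]\colon\ \Oh_\De\to\sF\boxtimes\sF^\vee[n].
\]
Up to sign, this is the morphism corresponding to $\mathrm{id}_\sF$ under the duality isomorphism $\De^!(\sF\boxtimes\sF^\vee[n])\cong\sF\otimes\sF^\vee$.

\begin{lemma}\label{lem:lef}
Let $\sE,\sF\in D^b(Y)$, and assume that $\sF$ has proper support. If $c=\coev_\sF\circ\ev_\sE$ vanishes on an open neighbourhood of $\De$, then $\chi(\sE^\vee\otimes\sF)=0$.
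\end{lemma}

\begin{proof}
Set $W=\sE^\vee\otimes\sF$. View $c$ as a class in $H^0(Y\times Y,W\boxtimes W^\vee[n])$. Up to sign, it is the Gysin image of $\mathrm{id}_W$ under the diagonal embedding. By the K\"unneth formula,
\[
c\in H^*(Y,W)\otimes H^*(Y,W^\vee[n]).
\]
The two factors are finite dimensional, and are dual by Serre duality.

For $u\in H^*(Y,W)$, multiply $c$ by $p_2^*u$ and contract $W^\vee$ with $W$. By the projection formula, the result is the Gysin image of $u$. Its direct image under $p_1$ is $u$, because $p_1$ restricts to the identity on $\De$. Thus $c$ is the tensor representing the identity of the graded vector space $H^*(Y,W)$, up to an overall sign. The Serre pairing therefore takes $c$ to $\pm\chi(W)$.

On the other hand, the Serre pairing is the composite of three maps: restriction to $\De$, the contraction $W\otimes W^\vee[n]\to\omega_Y[n]$, and the trace on cohomology with proper support. The first of these takes $c$ to zero.
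\end{proof}

\subsection{Dual bases}

\begin{prop}\label{prop:dual}
If (\ref{eq:star}) holds, then $\chi(\sR_\rho\otimes\sS_\si)=\delta_{\rho\si}$ for all irreducible representations $\rho,\si$.
\end{prop}

\begin{proof}
For $E\in D^b(\La)$, put $E^\vee=\RHom_\La(E,\La)$. Evaluation is a morphism of bimodules $E\otimes_\C E^\vee\to\La$. Its dual is a morphism $\La\to E\otimes_\C E^\vee[n]$. Applying $\Theta$ to these gives
\[
a_E\colon\Psi E\boxtimes(\Psi E)^\vee\to\sK
\qquad\text{and}\qquad
b_E\colon\sK\to\Psi E\boxtimes(\Psi E)^\vee[n].
\]
By construction, $\ep a_E=\ev_{\Psi E}$. By naturality of (\ref{eq:dual}), $b_E=s^*a_E^\vee[n]$, and therefore $b_E\eta=\coev_{\Psi E}$.

Choose an idempotent $e\in\C G$ with $\C Ge\cong\rho$. Set $P=\La e$, so that $\Psi P=\sR_\rho^\vee$. The composite $b_\si a_P$ is obtained by applying $\Theta$ to a morphism of bimodules
\[
\La e\otimes_\C e\La\longrightarrow\si\otimes_\C\si^\vee[n].
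\]
Such morphisms form the space $H^0(e\si\otimes\si^\vee e[n])$. If $\rho\ne\si$, then $e\si=0$, and hence $b_\si a_P=0$.

Outside $\Supp\sN$, the morphism $\ep$ is an isomorphism and $\eta\ep$ is multiplication by a unit of $R$. Therefore
\[
\coev_{\sS_\si}\circ\ev_{\sR_\rho^\vee}=b_\si\,\eta\ep\,a_P
\]
vanishes there. By (\ref{eq:star}) and Lemma~\ref{lem:lef}, $\chi(\sR_\rho\otimes\sS_\si)=0$ for $\rho\ne\si$.

It remains to find the diagonal entries. The number $\chi(\sR_\rho\otimes\Psi E_y)$ is independent of $y$, because it is the rank of the perfect complex $\mathbf Rp_{2*}(p_1^*\sR_\rho\otimes\sK)$. For $y$ over $X^\circ$, we have $\Psi E_y=\C_y$, so this number is $\dim\rho$. For $y\in Y_0$, the module $E_y$ has each $\si$ as a composition factor $\dim\si$ times. Thus
\[
\dim\rho=\sum_\si\dim\si\cdot\chi(\sR_\rho\otimes\sS_\si)=\dim\rho\cdot\chi(\sR_\rho\otimes\sS_\rho).\qedhere
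\]
\end{proof}

If $\sF$ is supported on $Y_0$, then in the Grothendieck group of $\La$-modules supported at the origin,
\begin{equation}\label{eq:class}
[\Phi\sF]=\sum_\rho\chi(\sR_\rho\otimes\sF)\,[\rho].
\end{equation}
So Proposition~\ref{prop:dual} says that $[\Phi\sS_\si]=[\si]$. By adjunction, $\chi(\sS_\rho,\sS_\si)=\chi_\La(\rho,\si)$, which the Koszul resolution of $\rho$ computes. This proves Corollary~\ref{cor:quiver} whenever (\ref{eq:star}) holds.

\section{Chains of ratios resolve $A$-clusters}\label{sec:chains}
We now assume the hypotheses of Theorem~\ref{th:1}. By Proposition~\ref{prop:split}, $Y$ is nonsingular. Fix an affine piece $U$ as in \ref{ssec:ratios}, with origin $y$, and write $E_y=\Oh_Z$. Everything is graded by $\Z^n$, and $\Ext^*_\La=(\Ext^*_S)^A$.

\subsection{The best ratio under a monomial}
We use two partial orders. For $a,b\in\Z^n$, write $a\le b$ for the coordinatewise order. For $m,m'\in M$, write $m\preceq m'$ if $m'-m$ is a nonnegative combination of the $\xi_i$. By (\ref{eq:sum}), the elements with $0\preceq m\preceq w$ are exactly the $\xi_I$.

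\begin{lemma}\label{lem:pi}
For $a\in\Z^n$, the set $\{m\in M\mid m\le a\}$ has a greatest element $\pi(a)$ for the order $\preceq$. The map $\pi$ satisfies
\[
a\le b\ \Rightarrow\ \pi(a)\preceq\pi(b),\qquad \pi(a+m)=\pi(a)+m,\qquad \pi(0)=0
\]
for $m\in M$. The algebra $\Oh_Z$ is based by the monomials $x^\gamma$ with $\gamma$ in $\Gamma=\pi^{-1}(0)$, and all other monomials are zero in it.
\end{lemma}

\begin{proof}
The monomials of $S$ with the same character $\rho$ as $x^a$ are the $x^{a-m}$ with $m\in M$ and $m\le a$. They generate $\sR_\rho(U)$, which is a free graded $\C[t]$-submodule of rank~1 of the ring of Laurent polynomials. So one of them, say $x^{a-\pi(a)}$, is a generator. Every other one is a multiple of it by a monomial in the $t_i$, which says that $m\preceq\pi(a)$.

The first two properties of $\pi$ follow from its definition. The third holds because $1$ generates the trivial bundle. For $a\ge0$, the monomial $x^a$ is the generator times $x^{\pi(a)}\in\C[t]$. It is therefore nonzero at $t=0$ if and only if $\pi(a)=0$.
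\end{proof}

For $J\subset\{1,\dots,n\}$, let $e_J\in\Z^n$ be its indicator vector. If $\gamma\in\Gamma$, then $\gamma\le\gamma+e_J\le\gamma+w$, and so
\begin{equation}\label{eq:cube}
0\preceq\pi(\gamma+e_J)\preceq w.
\end{equation}
Consider the Koszul resolution $S\otimes\bigwedge^\bullet V^*\otimes\Oh_Z$ of $\Oh_Z$. Its generators have degrees $\gamma+e_J$. An $A$-equivariant homomorphism to $\Oh_Z$ takes a generator of degree $a$ to a multiple of $x^{a-\pi(a)}$, so has weight $-\pi(a)$ on it. Thus (\ref{eq:cube}) gives two bounds:
\begin{align}
&\Tor^S_*(\Oh_Z,\C)_a=0\quad\text{unless }\pi(a)\preceq w; \label{eq:tor}\\
&\text{every weight of }\Ext^*_\La(\Oh_Z,\Oh_Z)\text{ is of the form }-\xi_I. \label{eq:wts}
\end{align}

\subsection{Rooted chains}\label{ssec:rooted}
A \emph{chain} is a sequence $c=(m_1,\dots,m_k)$ in $M$ with $0\prec m_1\prec\dots\prec m_k$. Its \emph{top} is $m_k$. Its \emph{degree} $\al(c)$ is the coordinatewise maximum of $0,m_1,\dots,m_k$. The empty chain has top and degree $0$. We call $c$ \emph{rooted} if
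\[
\pi\bigl(\al(m_1,\dots,m_j)\bigr)=m_j\qquad\text{for }j=1,\dots,k.
\]
Every subchain of a rooted chain is rooted. Indeed, a subchain $c'$ with top $m_j$ satisfies $m_j\le\al(c')\le\al(m_1,\dots,m_j)$, and applying $\pi$ gives $\pi(\al(c'))=m_j$. The rooted chains therefore form a simplicial complex.

Let $F_k$ be the free $S$-module with a generator $[c]$ of degree $\al(c)$ for each rooted chain of length $k$. Define
\[
\partial[c]=\sum_j(-1)^{j-1}x^{\al(c)-\al(c\setminus m_j)}\,[c\setminus m_j].
\]

\begin{lemma}\label{lem:res}
$F_\bullet$ is a free resolution of $\Oh_Z$.
\end{lemma}

\begin{proof}
For $a\ge0$, the part of $F_\bullet$ of degree $a$ is the augmented chain complex of the simplicial complex of rooted chains with $\al(c)\le a$. The members of any such chain are $\preceq\pi(a)$.

If $\pi(a)=0$, only the empty chain occurs, and it accounts for the basis element $x^a$ of $\Oh_Z$.

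If $\pi(a)\ne0$, the simplicial complex is a cone with apex $\pi(a)$, so is acyclic. To see this, take a rooted chain $c$ with $\al(c)\le a$ whose top is not $\pi(a)$, and append $\pi(a)$ to it. The new chain $c'$ satisfies $\pi(a)\le\al(c')\le a$. Hence $\pi(\al(c'))=\pi(a)$, and $c'$ is rooted.
\end{proof}

\subsection{Counting the Ext groups}

\begin{prop}\label{prop:ext}
Every chain of elements $\xi_I$ is rooted, and
\[
\dim\Ext^*_\La(\Oh_Z,\Oh_Z)=2^n.
\]
\end{prop}

\begin{proof}
We compute Ext from $\Hom_S(F_\bullet,\Oh_Z)^A$. Each rooted chain $c$ with top $m$ contributes one homomorphism $\varphi_c$, of weight $-m$. It takes $[c]$ to $x^{\al(c)-m}$ and the other generators to zero.

Suppose that a rooted chain $c'$ is obtained from $c$ by inserting one element. Then
\[
\varphi_c(\partial[c'])=\pm x^{\al(c')-m}.
\]
By Lemma~\ref{lem:pi}, this is nonzero in $\Oh_Z$ if and only if $c'$ also has top $m$. In that case it equals $\pm\varphi_{c'}([c'])$.

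For $m\succ0$, let $L_m$ be the simplicial complex obtained from the rooted chains with top $m$ by deleting $m$. (It is void if there are no such chains.) We have just shown that
\begin{equation}\label{eq:link}
\Ext^k_\La(\Oh_Z,\Oh_Z)_{-m}=\widetilde H^{k-2}(L_m,\C).
\end{equation}
The weight $0$ part comes from the empty chain, and has dimension~1. By (\ref{eq:wts}), the only other weights to consider are $-\xi_I$ with $I\ne\emptyset$.

The complex $L_{\xi_I}$ is a subcomplex of the complex of all chains of proper nonempty subsets of $I$. The latter is the barycentric subdivision of the boundary of a simplex, a sphere of dimension $|I|-2$. (For $|I|=1$, it consists of the empty simplex only.) A proper subcomplex of this sphere has no reduced cohomology in degree $|I|-2$.

Now $\ep$ is equivariant for the torus, and has a section by Proposition~\ref{prop:split}. By (\ref{eq:fibre}), it induces a surjection of graded vector spaces
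\[
\Ext^k_\La(\Oh_Z,\Oh_Z)^*\longrightarrow\textstyle\bigwedge^kT_y^*Y.
\]
For $k=|I|$, the right side contains $\bigwedge_{i\in I}dt_i$, of weight $\xi_I$. So (\ref{eq:link}) gives $\widetilde H^{|I|-2}(L_{\xi_I},\C)\ne0$, and $L_{\xi_I}$ must be the whole sphere.

Thus every chain with top $\xi_I$ is rooted. Moreover, each of the $2^n$ subsets $I$ contributes exactly one dimension to Ext.
\end{proof}

\subsection{Example: $\frac1{2^n-1}(1,2,4,\dots,2^{n-1})$}
This singularity is known to have a crepant resolution \cite{DHZ}. We check that it satisfies the hypothesis of Theorem~\ref{th:1}. Read the indices of the $x_i$ modulo $n$, so that $x_i^2$ and $x_{i+1}$ have the same character.

Take a nonempty subset $J\subset\Z/n$. For $i\in J$, let $d_i\in\{1,\dots,n\}$ be the distance to the next element of $J$. Consider the $n$ ratios
\[
x_{i+k}/x_i^{2^k}\quad(0<k<d_i)\qquad\text{and}\qquad x_i^{2^{d_i}}/x_{i+d_i},\qquad\text{for }i\in J.
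\]
Their exponents have determinant $\pm(2^n-1)$, so base $M$. Their product is $x_1\cdots x_n$.

Next consider the monomials $\prod_{i\in J}x_i^{a_i}$ with $0\le a_i<2^{d_i}$, omitting the largest. By binary expansion, there is one in each character. Every monomial of $S$ is one of these times a product of the ratios, so the ratios are the coordinates on an affine piece of $Y$.

This gives $2^n-1=|A|$ basic simplexes, which fill the junior simplex by volume. Hence $Y$ is crepant. The singularity is isolated, so $\dim Y\times_XY=2n-2$, and \cite{BKR} does not apply for any $n\ge4$.

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}
The set $\Supp\sN$ is the locus where $\ep$ is not an isomorphism. Its intersection with $\De\cong Y$ is therefore closed and invariant under the torus. By Proposition~\ref{prop:ext}, this intersection contains no fixed point. Every orbit closure in $Y$ contains a fixed point, so (\ref{eq:star}) holds.

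\begin{proof}[Proof of Theorem~\ref{th:1}]
(i) Let $\Oh_Z=E_y$ be any cluster on the birational component. The tangent space of $\AHilb\C^n$ at this point is
\[
\Hom_S(I_Z,\Oh_Z)^A=\Ext^1_\La(\Oh_Z,\Oh_Z).
\]
It has dimension $n$ by (\ref{eq:star}) and (\ref{eq:fibre}). The birational component also has dimension $n$, so $\AHilb\C^n$ is nonsingular at each of its points. It is thus a nonsingular connected component, equal to its normalisation $Y$.

(ii) Proposition~\ref{prop:dual} gives $\chi(\sR_\rho\otimes\sS_\si)=\delta_{\rho\si}$. Hence the $\sR_\rho$ base a free direct summand of $K(Y)$ of rank $|A|$.

Choose a general 1-parameter subgroup in the interior of the positive orthant. Since $Y$ is projective over $X$, its attracting sets pave $Y$ by affine spaces, one for each basic simplex of the fan. There are $|A|$ of these simplexes, by volume. Write $C_1,\dots,C_{|A|}$ for the closures of the cells. The classes $[\Oh_{C_j}]$ generate $K(Y)$. An Abelian group with $|A|$ generators and a direct summand $\Z^{|A|}$ is equal to that summand.

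(iii) Let $\mathcal D\subset D^b(Y)$ be the triangulated subcategory generated by the $\sR_\rho$. By Proposition~\ref{prop:split}, every object is a summand of an object of $\mathcal D$. Thomason's theorem (\cite{T}, Theorem~2.1) says that such a subcategory is determined by its image in $K(Y)$. This image is all of $K(Y)$ by (ii), so $\mathcal D=D^b(Y)$.

(iv) The fundamental classes $[C_j]$ form a $\Z$-basis of the Borel--Moore homology of $Y$, which is $H^*(Y,\Z)$. By (ii), the virtual bundle
\[
\sum_\rho\chi(\Oh_{C_j}\Lotimes\sS_\rho)\,\sR_\rho
\]
has class $[\Oh_{C_j}]$. Its Chern character is $[C_j]$ plus terms of higher degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $F'_\bullet\subset F_\bullet$ be the subcomplex spanned by the rooted chains with top $\preceq w$. By Proposition~\ref{prop:ext}, these are all the chains of elements $\xi_I$.

In $F_\bullet\otimes_S\C$, the part of degree $a$ is based by rooted chains with $\al(c)=a$, and all of these have top $\pi(a)$. This part is contained in $F'_\bullet\otimes_S\C$ if $\pi(a)\preceq w$. Otherwise it meets $F'_\bullet\otimes_S\C$ in zero, and is exact by (\ref{eq:tor}). So $F'_\bullet\to F_\bullet$ becomes a quasi-isomorphism after tensoring with $\C$. By the graded Nakayama lemma, it is a quasi-isomorphism. This is the required resolution; in particular, the $x^{\xi_I^+}$ generate $I_Z$.

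Let $Q$ be the quotient of $\C[t,x]$ by the equations (\ref{eq:eqns}). These equations hold in $\sT(U)$, so $Q$ maps onto $\sT(U)$. An interior vector of the cone of $U$ grades $Q$, giving positive degree to all the variables. Since $Q/(t)=\Oh_Z$, the $x^\gamma$ with $\gamma\in\Gamma$ generate $Q$ over $\C[t]$. They form a basis of $\sT(U)$, so $Q=\sT(U)$.
\end{proof}

\section{Proof of Theorem \ref{th:3}}

\subsection{Counting dimensions}\label{ssec:count}
We use the following consequence of the acyclicity lemma \cite{PS}. Consider a nonexact complex of finite free modules over a regular local ring, with terms in degrees $-\ell,\dots,0$. Then every component of its support has codimension $\le\ell$. If the support has codimension exactly $\ell$, the complex resolves a Cohen--Macaulay module.

By stability, $\Hom_\La(E_{y'},E_y)$ is zero for $y\ne y'$ and is $\C$ for $y=y'$. By Serre duality, the same holds for $\Ext^n$. So (\ref{eq:fibre}) shows that $\sN$ is locally a free complex in degrees $1-n,\dots,-1$.

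Since $Y$ is an open subscheme of $\sM_\theta$, we also have $\Ext^1_\La(E_y,E_y)=T_yY$. This space and its dual $\Ext^{n-1}_\La(E_y,E_y)$ have dimension $n$, so both are accounted for by $\Oh_\De$. Near a point of $\De$, the complex $\sN$ is therefore a free complex in degrees $2-n,\dots,-2$.

If $\sN$ is nonzero at such a point, its support has codimension $\le n-4$ in $Y\times Y$, that is, dimension $\ge n+4$. But it is contained in $Y\times_XY$. Hence (\ref{eq:star}) holds if $\dim Y\times_XY\le n+3$. This inequality is automatic for $n\le5$, because $\dim Y\times_XY\le2n-2$.

Proposition~\ref{prop:dual} now gives $\chi(\sR_\rho\otimes\sS_\si)=\delta_{\rho\si}$. By Riemann--Roch with supports, if $\sF$ has proper support, then $\chi(\sG\otimes\sF)$ depends on $\sG\in K(Y)$ only through $\ch\sG\in H^*(Y,\Q)$, and does so linearly. So the $\ch\sR_\rho$ are linearly independent.

By Batyrev's theorem \cite{B}, $\dim H^*(Y,\Q)$ is the number of conjugacy classes of $G$. The $\ch\sR_\rho$ therefore form a basis, and
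\[
\ch\sG=\sum_\rho\chi(\sG\otimes\sS_\rho)\ch\sR_\rho\qquad\text{for all }\sG\in K(Y).
\]
The coefficients are integers, which proves (i).

\subsection{The fourfold case}
Let $n=4$, and suppose that $\sN\ne0$. Locally, $\sN$ is a free complex in degrees $-3,-2,-1$, and its support has codimension $\ge2$. Hence $\sN=\sF[1]$ for a Cohen--Macaulay sheaf $\sF$ of pure dimension~6.

Consider a component of $Y\times_XY$ other than $\De$. If its image in $X$ has dimension $d$, its own dimension is at most $d+2(3-d)$. So a 6-dimensional component is a product of two divisors contracted to the same point. Only finitely many points of $X$ have a 3-dimensional fibre. The scalars $\C^*$ act on $X$ and $Y$, so any such point is the origin. The cycle of $\sF$ is therefore
\[
\sum c_{ij}\,D_i\times D_j,
\]
where the $D_i\subset Y_0$ are prime divisors of $Y$, and the $c_{ij}\ge0$ are not all zero.

Let $C\subset Y_0$ be a curve. By (\ref{eq:class}) and Proposition~\ref{prop:dual}, the equality
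\[
\chi(\sG\otimes\Psi\Phi\Oh_C)=\chi(\sG\otimes\Oh_C)
\]
holds for $\sG=\sR_\rho$. By (i), it holds for all $\sG\in K(Y)$. Since the kernel of $\Psi\Phi$ is $\Oh_\De\oplus\sF[1]$, this says that
\begin{equation}\label{eq:zero}
\chi\bigl(Y\times Y,\ \sF\Lotimes(\sG\boxtimes\Oh_C)\bigr)=0.
\end{equation}

Take $\sG=(1-L^{-1})^3$, where $L$ is very ample. Then $\sF\otimes p_1^*\sG$ is represented by the restriction of $\sF$ to three general members of $|L|$ in the first factor. The direct image of this restriction under $p_2$ is a torsion sheaf on $Y$, with divisor
\[
D=\sum c_{ij}\,(L^3\cdot D_i)\,D_j.
\]
So (\ref{eq:zero}) reads $D\cdot C=0$. Thus $D$ is a nonzero effective exceptional divisor that has degree zero on every curve contracted by $f$. This contradicts the negativity lemma (\cite{KM}, Lemma~3.39). Hence $\sN=0$, and $\Phi$ is fully faithful.

To finish, let $B$ be the cone of the unit morphism $\La\to\Phi\Psi\La$. Then $\Psi B=0$, and $B$ vanishes over $X^\circ$. For $\sE\in D^b(Y)$ supported on a fibre of $f$, adjunction gives $\RHom(B,\Phi\sE)=0$. By Serre duality, $\RHom(\Phi\sE,B)=0$.

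Take $\sE$ to be $\Psi\La$ tensored with the Koszul complex on generators of a maximal ideal of $R$. As the ideal varies, Nakayama's lemma gives $\RHom(\Phi\Psi\La,B)=0$. The morphism $\Phi\Psi\La\to B$ is then zero, so $B[-1]$ is a direct summand of $\La$. But $\La$ is torsion free over $R$, so $B=0$.

Thus the image of $\Phi$ contains $\La$. It is a thick subcategory, so $\Phi$ is an equivalence. The projective modules $\La\otimes_{\C G}\rho$ base the Grothendieck group of $\La$, and $\Psi$ takes them to the $\sR_\rho^\vee$. Dualising proves (ii). \qed

\subsection{Remarks}\label{ssec:left}
\begin{enumerate}
\item For any $G$ and $n$, Sections \ref{sec:split} and \ref{sec:euler} reduce Reid's statement on K theory, modulo $\ker(\ch)$, to the local equality $\dim\Ext^*_\La(E_y,E_y)=2^n$. Our proof of this equality for large $n$ needs monomials. We do not know whether it holds for all non-Abelian groups with $n\ge6$.

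\item Condition (\ref{eq:star}) leaves room for $\sN$ to be nonzero away from the diagonal, with cohomology sheaves whose classes cancel. For $n=4$ there is only one such sheaf, so no cancellation is possible. We have not excluded this for $n\ge5$.

\item The basis of cohomology in Theorem~\ref{th:1}(iv) depends on a choice of paving. We do not attach its elements to individual characters, as Reid's recipe \cite{R,C} does for $n=3$.
\end{enumerate}

\end{document}
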